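\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\title{On the density theorem for points and halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\norm}[1]{\lVert #1\rVert}
\newcommand*{\ip}[1]{\langle #1\rangle}
\newcommand*{\veps}{\varepsilon}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\maketitle

\begin{abstract}
Pach's overlap theorem rests on the fact that dense geometric hypergraphs contain complete partite subhypergraphs with parts of linear size. At density $\veps$ in $\R^d$, the known bounds on these parts have the form $\veps^{\Theta(d)}n$. We show that for points and halfspaces the exponent is sublinear, namely $O(d^{8/9}\log^{1/9}d)$. Thus the exponent $\lfloor d/2\rfloor$ that comes from the upper bound theorem is not optimal in Zarankiewicz's problem for halfspaces. Neither is it optimal in halfspace emptiness searching. As a consequence, for every large fixed $d$, the Euclidean minimum spanning tree of $n$ points in $\R^d$ can be computed exactly in expected time $O(n^{2-d^{-0.9}})$. This improves the $n^{2-\Theta(1/d)}$ bound of Agarwal, Edelsbrunner, Schwarzkopf and Welzl from 1991.
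\end{abstract}

\section*{Introduction}
\paragraph{Pach's theorem and the density theorem.}
Pach \cite{pach} proved that any $d+1$ sets of $n$ points in $\R^d$ have subsets of size $c_dn$ whose transversal simplices share a point. One proof has two steps. An overlap theorem supplies a point in a positive fraction of the transversal simplices. A \emph{density theorem} \cite{fglnp,fps} then finds, in the dense hypergraph formed by these simplices, a complete partite subhypergraph with parts of linear size.

The first step holds for continuous maps \cite{gromov}. The second does not \cite{bmnt}: Bukh and Hubard \cite{bukh_hubard} constructed maps for which the parts can only be polylogarithmic. So it is the density theorem that tells straight simplices from curved ones, and we would like to know how strong it really is.

Fox, Pach and Suk \cite{fps} showed that a semi-algebraic hypergraph in $\R^d$ of bounded complexity and of density $\veps$ has a complete partite subhypergraph with parts of size $\Omega(\veps^{O(d)}n)$. An exponent linear in $d$ is unavoidable for the incidence graphs of points and hyperplanes \cite{apfelbaum_sharir}.

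\paragraph{Halfspaces.}
After linearization, every semi-algebraic relation is a Boolean combination of relations of a single kind: a point lies in a halfspace. For this basic relation the best bounds come from Matou\v{s}ek's shallow cuttings \cite{matousek}, and ultimately from the fact that a $d$-polytope with $r$ facets has $O(r^{\lfloor d/2\rfloor})$ faces. For example, Chan and Har-Peled \cite{chan_harpeled} proved that $n$ points and $n$ halfspaces with no $K_{s,s}$ in their incidence graph have $O(n^{2-2/(\lfloor d/2\rfloor+1)})$ incidences. The known constructions only force an exponent of order $\sqrt d$ in place of $d/2$ (see the last section). We show that the true exponent is not linear in~$d$.

Throughout, logarithms are natural, $d\geq 2$, and
\[
  \kappa_d= C d^{8/9}(\log d)^{1/9},
\]
where $C$ is a sufficiently large absolute constant. We write $c_d$ for positive constants that depend only on~$d$.

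\begin{theorem}\label{thm:density}
Let $Q$ be a finite set of points and $\mathcal H$ a finite set of halfspaces in $\R^d$, with at least $\veps\abs{Q}\abs{\mathcal H}$ incidences. Then there are $Q'\subset Q$ and $\mathcal H'\subset\mathcal H$ with
\[
  \abs{Q'}\geq c_d\veps^{\kappa_d}\abs{Q},\qquad \abs{\mathcal H'}\geq c_d\veps^{\kappa_d}\abs{\mathcal H}
\]
such that every halfspace of $\mathcal H'$ contains every point of $Q'$.

In particular, $n$ points and $n$ halfspaces with no $K_{s,s}$ in their incidence graph have $O_d(s^{1/\kappa_d}n^{2-1/\kappa_d})$ incidences.
\end{theorem}

The theorem covers the vertex--facet incidences of $d$-polytopes. By lifting, it also covers points and balls in $\R^{d-1}$.

\paragraph{Searching.}
The exponent $\lfloor d/2\rfloor$ also governs halfspace emptiness queries. With space $m$, the classical data structures answer a query in time about $n/m^{1/\lfloor d/2\rfloor}$; see \cite{matousek,agarwal_erickson,chan}. With quadratic space this is $n^{1-\Theta(1/d)}$. This trade-off is not optimal either. We work in the real RAM model, with no assumption on the precision of the coordinates.

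\begin{theorem}\label{thm:search}
For fixed $d$, any $n$ points in $\R^d$ can be preprocessed deterministically, in time and space $O(n^{2-1/\kappa_d})$, so that one can decide in time $O(n^{1-1/\kappa_d})$ whether a given open halfspace contains one of the points.
\end{theorem}

\begin{corollary}\label{cor:algorithms}
For every sufficiently large fixed $d$, the Euclidean minimum spanning tree, a bichromatic closest pair and the diameter of $n$ points in $\R^d$ can be computed exactly in expected time $O(n^{2-d^{-0.9}})$. After preprocessing in the same time, exact nearest neighbor queries can be answered in expected time $O(n^{1-d^{-0.9}})$.
\end{corollary}

For the first two problems, Agarwal, Edelsbrunner, Schwarzkopf and Welzl \cite{aesw} obtained the running time $n^{2-2/(\lceil d/2\rceil+1)+\delta}$ for every $\delta>0$. To our knowledge this exponent has not been improved since; see \cite{williams} for a discussion of the $n^{2-\Theta(1/d)}$ barrier. Our bounds overtake the classical ones only when $d$ is very large.

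We first reduce Theorem~\ref{thm:density} to a statement about pseudorandom measures on incidences, Proposition~\ref{prop:main}. Next we prove that proposition, which is the heart of the paper. Then we deduce Theorem~\ref{thm:search} and its corollary. The last section has the lower bound and some questions.

\section*{Spread measures: proof of Theorem~\ref{thm:density}}
\paragraph{Notation.}
Put $D=d+1$. Since $\R^d$ embeds in spaces of higher dimension, we may assume that $D$ exceeds any given absolute constant. For a large absolute constant $C_0$, let
\[
  \kappa=\bigl\lceil C_0D^{8/9}(\log D)^{1/9}\bigr\rceil,\qquad p=\frac{\kappa}{\kappa-1},\qquad \beta=1-\frac1{2\kappa},\qquad \veps_0=e^{-10\kappa}.
\]
The constant $C$ is chosen so that $\kappa_d\geq 3\kappa$.

A \emph{halfspace graph} $E\subset X\times Y$ is the incidence graph of a finite set of points and a finite set of halfspaces in $\R^d$. We move the boundary hyperplanes off the points and pass to homogeneous coordinates. Then $X,Y\subset\R^D$, with $\ip{x,y}<0$ for the edges and $\ip{x,y}>0$ for the non-edges. After a perturbation, any $D$ or fewer vectors of $X$ are linearly independent, and the same holds for~$Y$.

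\paragraph{Cuttings.}
We need the standard construction of cuttings \cite{clarkson} with an explicit dependence on the dimension; a similar count appears in \cite{bkms}. An affine function \emph{cuts} a simplex if it takes both a positive and a negative value on it.

\begin{lemma}\label{lem:cutting}
Fix a finitely supported probability measure on the affine functions on $\R^k$, and let $0<\alpha<1/2$. Every bounded subset of $\R^k$ can be covered by $(k/\alpha)^{O(k)}$ closed simplices, each of which is cut by a set of functions of measure at most~$\alpha$.
\end{lemma}
\begin{proof}
The sets $\{f: f(u)>0>f(v)\}$, for $u,v\in\R^k$, form a family of VC-dimension $O(k)$. By the $\veps$-net theorem \cite{haussler_welzl}, some $r=(k/\alpha)^{O(1)}$ functions meet every such set of measure more than $\alpha/(k+1)^2$. Their zero sets divide a large simplex into at most $(r+1)^k$ polytopes. Every face of these polytopes has at most $r+k+1$ facets, so the barycentric subdivision of each polytope has at most $(r+k+1)^k$ simplices. None of these simplices is cut by any of the $r$ functions. The claim follows by summing over the ordered pairs of vertices of a simplex.
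\end{proof}

\paragraph{The reduction.}
The notion of pseudorandomness that we use is hypercontractivity.

\begin{definition}
A probability measure $\omega$ on $E$, with marginals $\mu$ on $X$ and $\nu$ on $Y$, is \emph{spread} if
\begin{equation}\label{eq:spread}
  \int f(x)g(y)\,d\omega\leq\norm{f}_{L^p(\mu)}\norm{g}_{L^p(\nu)}\qquad\text{for all }f,g\geq0.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:main}
If a halfspace graph $E$ carries a spread measure with marginals $\mu$ and $\nu$, then $(\mu\times\nu)(E)\geq\veps_0$.
\end{proposition}

Assuming the proposition, we prove a weighted form of Theorem~\ref{thm:density} by passing to an extremal subconfiguration.

\begin{lemma}\label{lem:reduction}
Let $E\subset X\times Y$ be a halfspace graph, and let $\mu,\nu,\omega$ be any probability measures on $X,Y,E$ respectively. Suppose that
\[
  \omega(S\times T)\leq K\bigl(\mu(S)\nu(T)\bigr)^\beta\qquad\text{for all }S\subset X,\ T\subset Y.
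\]
Then there is $S\times T\subset E$ with $\mu(S),\nu(T)\geq c_dK^{-3\kappa}$.
\end{lemma}
\begin{proof}
Note that $K\geq1$, and that we may discard the vertices of measure zero. Choose $f,g\geq0$ with $\norm f_{L^p(\mu)}=\norm g_{L^p(\nu)}=1$ that maximize $\Lambda=\int fg\,d\omega$. Then $\Lambda\geq1$. Define probability measures
\[
  \omega'=fg\,\omega/\Lambda,\qquad \mu'=f^p\mu,\qquad \nu'=g^p\nu.
\]
By maximality, $\int uv\,d\omega'\leq\norm u_{L^p(\mu')}\norm v_{L^p(\nu')}$ for all $u,v\geq 0$. Equality holds at $u=v=1$, and differentiating there shows that $\mu'$ and $\nu'$ are the marginals of $\omega'$. So $\omega'$ is spread, and $(\mu'\times\nu')(E)\geq\veps_0$.

For $s\geq1$, Markov's inequality gives $\mu(f>s)^\beta\leq s^{-p\beta}\leq s^{-1-1/(2\kappa)}$, and likewise for $g$. Hence, for $R\geq1$,
\begin{align*}
  \mu'(f>R)\leq\int_{f>R}fg\,d\omega
  &\leq K\int_0^\infty\mu\bigl(f>\max(s,R)\bigr)^\beta ds\int_0^\infty\nu(g>s)^\beta ds\\
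  &\leq K(1+2\kappa)^2R^{-1/(2\kappa)}.
\end{align*}
The same bound holds for $\nu'(g>R)$. With $R=(36\kappa^2K/\veps_0)^{2\kappa}$, both are at most $\veps_0/4$. So the set $E'$ of edges on which $f,g\leq R$ has $(\mu'\times\nu')$-measure at least $\veps_0/2$.

Apply Lemma~\ref{lem:cutting} in $\R^D$, with $\alpha=\veps_0/4$, to the functions $\ip{x,\cdot}$ with $x\sim\mu'$. Assign each $y\in Y$ to a simplex that contains it. For some simplex $\sigma$, the edges $(x,y)\in E'$ such that $y$ is assigned to $\sigma$ and $x$ does not cut $\sigma$ have measure at least $c_d$. Let $S$ and $T$ be the sets of endpoints of these edges. For $x\in S$, the function $\ip{x,\cdot}$ is negative somewhere on $\sigma$, and so it is nowhere positive on $\sigma$. Thus $S\times T\subset E$. Finally, $\mu(S)\geq R^{-p}\mu'(S)$ and $\nu(T)\geq R^{-p}\nu'(T)$, where $p\leq 3/2$.
\end{proof}

Theorem~\ref{thm:density} is the case when $\mu,\nu,\omega$ are uniform and $K=1/\veps$.

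\section*{Sparse graphs are not spread: proof of Proposition~\ref{prop:main}}
\paragraph{Outline.}
Suppose that $\omega$ is spread, but $(\mu\times\nu)(E)<\veps_0$. Discard the vertices of measure zero. For $(x,y)\sim\omega$, let $\mu_y$ be the law of $x$ given $y$. It is a cloud of points inside the halfspace $y$. For $T\subset Y$, let $\nu_T$ be $\nu$ conditioned on $T$, and let $\mu_T=\int\mu_y\,d\nu_T(y)$.

We use \eqref{eq:spread} in two ways. First, the second moments of a typical cloud agree with those of $\mu$ in all but a few directions. This is in essence Forster's argument on sign rank \cite{forster}. Second, if $T$ is not too small, then $\mu_T$ hardly exceeds $\mu$ anywhere. So, if all the clouds in $T$ avoid a set $S$, the second moments carried by $S$ are missing from $\mu_T$, and nothing can make up for them. We reach a contradiction by finding many such avoided sets.

Put
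\[
  M=\lceil256D^2/\kappa^2\rceil,\qquad \eta=\frac1{64M}.
\]
In this section the implied constants are absolute and independent of $C_0$, and $D$ is large in terms of $C_0$. In particular, $M\geq2$ and $65M^2\leq D$. We also have $M^4\log D\leq257^4D^8\log D/\kappa^8$, and so
\begin{equation}\label{eq:budget}
  M^3\log D=O(C_0^{-9})\cdot\eta\kappa .
\end{equation}

\paragraph{Consequences of being spread.}
Applying \eqref{eq:spread} to the indicators of a vertex and of its neighborhood shows that every atom of $\mu$ and of $\nu$ has mass at most $\veps_0^{1/p}\leq e^{-5\kappa}<1/D$. By general position, $\mu$ then satisfies the hypothesis of the following theorem.

\begin{theorem}[Radial isotropic position \cite{barthe,forster}]
Let $\mu$ be a finitely supported probability measure on $\R^D\setminus\{0\}$ such that $\mu(V)<\dim V/D$ for every proper non-zero subspace $V$. Then there is an invertible matrix $A$ such that the unit vector $\hat x=Ax/\abs{Ax}$ satisfies $D\int\hat x\hat x^{\mathsf T}d\mu=I$.
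\end{theorem}

Replacing $x$ by $\hat x$ and $y$ by $A^{-\mathsf T}y$ preserves the graph. So we assume that $X$ consists of unit vectors and that $D\int xx^{\mathsf T}d\mu=I$. Put
\[
  \Sigma_y=D\int xx^{\mathsf T}d\mu_y,\qquad m_y=D\int x\,d\mu_y,\qquad m=D\int x\,d\mu,
\]
and define $\Sigma_T$ from $\mu_T$ in the same way. For a matrix, $\norm\cdot$ is the Hilbert--Schmidt norm.

Let $u(x)$ and $v(y)$ have mean $0$ and variance $1$. Substituting $f=1+su$ and $g=1+sv$ in \eqref{eq:spread} and letting $s\to0$ gives $\int uv\,d\omega\leq p-1\leq2/\kappa$, as in \cite{ahlswede_gacs}. Equivalently, for every function $u$ on $X$, the variance of $\int u\,d\mu_y$ is at most $4/\kappa^2$ times the variance of $u$. Summing this over the entries of $Dxx^{\mathsf T}$ and of $Dx$, we get
\[
  \E_{y\sim\nu}\bigl(\norm{\Sigma_y-I}^2+\abs{m_y-m}^2\bigr)\leq 8D^2/\kappa^2 .
\]
Hence at least half of $Y$, by measure, satisfies
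\begin{equation}\label{eq:good}
  \norm{\Sigma_y-I}^2+\abs{m_y-m}^2\leq M/16 .
\end{equation}

Next, for $0\leq f\leq1$, inequality \eqref{eq:spread} gives $\int f\,d\mu_T\leq\nu(T)^{-1/\kappa}(\int f\,d\mu)^{1-1/\kappa}$. Since $D^{10/\kappa}\leq e^{\eta/4}$ by \eqref{eq:budget}, it follows that
\begin{equation}\label{eq:upper}
  \int f\,d\mu_T\leq(1+\eta)\Bigl(\int f\,d\mu+D^{-10}\Bigr)\qquad\text{whenever }\nu(T)\geq e^{-\eta\kappa/4}.
\end{equation}

\paragraph{A common center.}
We show that many clouds can be reweighted so as to have almost the same first moment. The use of a Gaussian vector here is in the spirit of Rothvoss's proof \cite{rothvoss} of Lovett's bound for the log-rank problem.

\begin{lemma}\label{lem:center}
There is a set $T_0\subset Y$ with $\nu(T_0)\geq D^{-O(M)}$ whose elements satisfy \eqref{eq:good}, and there are measures $\tau_y$ with $\mu_y\leq\tau_y\leq3\mu_y$, such that
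\[
  \Bigl\lvert\int x\,d\tau_y-\int x\,d\tau_{y'}\Bigr\rvert\leq D^{-10}\qquad\text{for all }y,y'\in T_0.
\]
\end{lemma}
\begin{proof}
Fix $y$ satisfying \eqref{eq:good}. Let $K_y$ be the set of points within distance $D^{-10}$ of $D\int x\,d\tau$ for some measure $\tau$ with $\mu_y\leq\tau\leq3\mu_y$. Let $G,G'$ be independent standard Gaussian vectors in $\R^D$. Put $a=1/(10\sqrt{\log D})$ and $\rho=D^{-11}$, and consider
\[
  Z_y=D\int\bigl(2+a\ip{G,x}\bigr)x\,d\mu_y+a\rho G'=2m_y+a(\Sigma_yG+\rho G').
\]
For a unit vector $x$, truncating $2+a\ip{G,x}$ to $[1,3]$ changes it by at most $e^{-1/(2a^2)}=D^{-50}$ in expectation. As $D^{-49}+a\rho\sqrt D\leq D^{-10}/2$, Markov's inequality gives $\Pr[Z_y\in K_y]\geq1/2$.

We compare $Z_y$ with $Z=2m+aG$, whose law does not depend on $y$. Let $s_1,\dotsc,s_D\geq0$ be the eigenvalues of $\Sigma_y$, and let $\psi(t)=t-1-\log t$. The Kullback--Leibler divergence between the two Gaussians is
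\[
  \mathrm{KL}(Z_y\,\|\,Z)=\frac2{a^2}\abs{m_y-m}^2+\frac12\sum_i\psi(s_i^2+\rho^2).
\]
If $s\leq1/2$, then $\psi(s^2+\rho^2)\leq22\log D\leq88(s-1)^2\log D$. If $s\geq1/2$, then $\psi(s)\leq(s-1)^2/s$ gives
\[
  \psi(s^2+\rho^2)\leq\psi(s^2)+\rho^2=(s-1)^2+2\psi(s)+\rho^2\leq5(s-1)^2+\rho^2.
\]
So the divergence is $O(M\log D)$, by \eqref{eq:good}. By the data processing inequality, it is at least $\frac12\log(1/\Pr[Z\in K_y])-\log2$. Therefore $\Pr[Z\in K_y]\geq D^{-O(M)}$.

By averaging, some value of $Z$ lies in $K_y$ for a set $T_0$ of such $y$ with $\nu(T_0)\geq D^{-O(M)}$. The corresponding measures $\tau_y$ have first moments within $2D^{-11}$ of one another.
\end{proof}

By \eqref{eq:good} and the convexity of the norm,
\begin{equation}\label{eq:hs}
  \norm{\Sigma_T-I}^2\leq M/16\qquad\text{for every non-empty }T\subset T_0.
\end{equation}

\paragraph{An avoided set.}
The next lemma is the main step. The difficulty is that the numbers $\ip{x,y}$ can range over arbitrarily many orders of magnitude. We let a random sample choose the scale, by measuring $y$ against its distance from the span of $M-1$ other vectors. At that scale $y$ is a low-dimensional part plus a unit vector. A cutting controls the former, and the common center controls the latter. Write $\Pi_U$ for the orthogonal projection onto a subspace~$U$.

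\begin{lemma}\label{lem:step}
Let $T\subset T_0$ and $\nu(T)\geq e^{-\eta\kappa/8}$. There are $T'\subset T$ with $\nu(T')\geq D^{-O(M)}\nu(T)$, a set $S\subset X$, and an $M$-dimensional subspace $U$ such that
\[
  D\int_S\abs{\Pi_Ux}^2d\mu_T\geq\frac13,\qquad\text{and}\qquad\mu_y(S)\leq D^{-7}\quad\text{for all }y\in T'.
\]
\end{lemma}
\begin{proof}
\emph{Choosing the scale.} Sample $y_1,\dotsc,y_M$ independently from $\nu_T$. With probability at least $1-M^2e^{-4\kappa}$ they are distinct, and hence linearly independent. In that case let $U$ be their span, let $\theta_i>0$ be the distance from $y_i$ to the span of the others, and put
\[
  S_i=\{x\in X:\abs{\ip{x,y_i}}\geq D^{-2}\theta_i\},\qquad \xi_i=D\int_{S_i}\abs{\Pi_Ux}^2d\mu_T .
\]
Otherwise put $\xi_i=0$.

If $\sum_i t_iy_i$ is a unit vector, then $\abs{t_i}\theta_i\leq1$ for each $i$. So $\abs{\Pi_Ux}\leq MD^{-2}$ for every $x$ outside $\bigcup_iS_i$. By \eqref{eq:hs} and the Cauchy--Schwarz inequality, $\tr(\Pi_U\Sigma_T)\geq3M/4$. Hence, for a linearly independent sample,
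\[
  \sum_i\xi_i\geq\tr(\Pi_U\Sigma_T)-M^2D^{-3}\geq2M/3 .
\]
By symmetry, $\E\xi_M\geq1/2$. As $\xi_M\leq D$, we have $\xi_M\geq1/3$ with probability at least $1/(6D)$.

Fix $y_1,\dotsc,y_{M-1}$ so that the set $T^{(1)}$ of values of $y_M$ with $\xi_M\geq1/3$ has $\nu_T$-measure at least $1/(6D)$. Let $W$ be the span of the fixed vectors. Multiply each $y\in T^{(1)}$ by a positive number so that $y=w_y+e_y$, where $w_y\in W$ and $e_y$ is a unit vector orthogonal to $W$. Then, for every $y\in T^{(1)}$, the set and the subspace
\[
  S_y=\{x\in X:\abs{\ip{x,y}}\geq D^{-2}\},\qquad U_y=W+\R y
\]
satisfy the first conclusion of the lemma.

\smallskip\emph{Fixing the low-dimensional part.} Let $b_y(x)$ be $\ip{x,w_y}$ truncated to $[-2,2]$, and let
\[
  h_y(x)=b_y(x)+\ip{x,e_y}.
\]
Either $h_y(x)=\ip{x,y}$, or these two numbers have the same sign and absolute value at least $1$. So $h_y(x)<0$ exactly when $(x,y)\in E$, and $\abs{h_y}\geq D^{-2}$ on $S_y$. Also $\abs{h_y}\leq3$.

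Apply Lemma~\ref{lem:cutting} in $W$, with $\alpha=D^{-21}$, to the functions $w\mapsto\ip{x,w}-jD^{-10}$, where $x\sim\mu$ and $j$ is a uniform integer in $[-2D^{10},2D^{10}]$. One of the simplices contains $w_y$ for all $y$ in a set $T^{(2)}\subset T^{(1)}$ with $\nu(T^{(2)})\geq D^{-O(M)}\nu(T)$. Let $B$ be the set of those $x$ for which the function cuts this simplex for some $j$. Then $\mu(B)\leq D^{-10}$, and
\[
  \abs{b_y(x)-b_{y'}(x)}\leq D^{-10}\qquad\text{for all }y,y'\in T^{(2)}\text{ and }x\notin B.
\]
By \eqref{eq:budget} we have $\nu(T^{(2)})\geq e^{-\eta\kappa/4}$, and so \eqref{eq:upper} gives $\mu_{T^{(2)}}(B)=O(D^{-10})$.

\smallskip\emph{Using the common center.} Let $y,y'\in T^{(2)}$. The function $h_y$ is negative on the support of $\tau_y$, and likewise for $y'$. Therefore
\begin{align*}
  \int h_y\,d\tau_{y'}+\int h_{y'}\,d\tau_y
  &\leq\int(h_y-h_{y'})\,d(\tau_{y'}-\tau_y)\\
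  &=\int\ip{x,e_y-e_{y'}}\,d(\tau_{y'}-\tau_y)+\int(b_y-b_{y'})\,d(\tau_{y'}-\tau_y)\\
  &\leq2D^{-10}+6D^{-10}+12\mu_y(B)+12\mu_{y'}(B),
\end{align*}
where the last line uses Lemma~\ref{lem:center}. Averaging over independent $y,y'\sim\nu_{T^{(2)}}$ gives
\[
  \E\int h_y\,d\tau_{y'}\leq O(D^{-10}).
\]
Because $E$ is sparse, there is almost no cancellation in this integral. Indeed, $h_y(x)$ is negative only on $E$, and
\[
  (\mu_{T^{(2)}}\times\nu_{T^{(2)}})(E)\leq\veps_0/\nu(T^{(2)})^2\leq e^{-9\kappa}.
\]
Since $\abs{h_y}\leq 3$ and $\mu_{y'}\leq\tau_{y'}\leq3\mu_{y'}$, we obtain
\[
  \E\int\abs{h_y}\,d\mu_{y'}\leq\E\int h_y\,d\tau_{y'}+18e^{-9\kappa}\leq O(D^{-10}).
\]
So some $y\in T^{(2)}$ has $\mu_{T^{(2)}}(S_y)=O(D^{-8})$. Take $S=S_y$ and $U=U_y$, and let $T'$ consist of those $y'\in T^{(2)}$ with $\mu_{y'}(S)\leq D^{-7}$. By Markov's inequality, $\nu(T')\geq\nu(T^{(2)})/2$.
\end{proof}

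\paragraph{Too many avoided sets.}
Starting from $T_0$, apply Lemma~\ref{lem:step} a total of $\ell=65M^2$ times. All the sets that arise have measure at least $D^{-O(M^3)}$. By \eqref{eq:budget} this exceeds $e^{-\eta\kappa/8}$ if $C_0$ is large enough, so each application is legitimate. We obtain sets $T_0\supset T_1\supset\dotsb\supset T_\ell$, together with sets $S_k$ and subspaces $U_k$ for $1\leq k\leq\ell$. Put
\[
  S_k'=S_k\setminus\bigcup_{i<k}S_i,\qquad \Delta_k=D\int_{S_k'}xx^{\mathsf T}d\mu,\qquad\Delta=\sum_{k=1}^\ell\Delta_k .
\]
Note that $\mu_{T_k}(S_1\cup\dotsb\cup S_k)\leq D^{-6}$ for every $k$. Hence $D\int_{S_k'}\abs{\Pi_{U_k}x}^2d\mu_{T_{k-1}}\geq1/3-D^{-5}$, and \eqref{eq:upper} implies that
\begin{equation}\label{eq:piece}
  \tr(\Pi_{U_k}\Delta_k)\geq1/4 .
\end{equation}
For a unit vector $u$, apply \eqref{eq:upper} to the function that equals $\ip{x,u}^2$ outside $\bigcup_kS_k$ and vanishes on it. The result is
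\begin{equation}\label{eq:missing}
  u^{\mathsf T}\Sigma_{T_\ell}u\leq D^{-5}+(1+\eta)\bigl(1-u^{\mathsf T}\Delta u+D^{-9}\bigr)\leq1-u^{\mathsf T}\Delta u+2\eta .
\end{equation}

Let $\lambda_1,\dotsc,\lambda_r$ be the eigenvalues of $\Delta$ that exceed $4\eta$, with orthonormal eigenvectors $u_1,\dotsc,u_r$. Let $\Pi$ be the projection onto their span. By \eqref{eq:missing}, $u_i^{\mathsf T}(I-\Sigma_{T_\ell})u_i\geq\lambda_i/2$. So \eqref{eq:hs} yields
\[
  M/16\geq\sum_i\lambda_i^2/4\geq\eta\sum_i\lambda_i,\qquad\text{that is,}\qquad\tr(\Pi\Delta)\leq4M^2 .
\]
On the other hand, $(I-\Pi)\Delta_k(I-\Pi)\preceq(I-\Pi)\Delta(I-\Pi)\preceq4\eta I$ in the semidefinite order. Integrate the inequality
\[
  \abs{\Pi_{U_k}x}^2\leq2\abs{\Pi x}^2+2\abs{\Pi_{U_k}(I-\Pi)x}^2
\]
over $S_k'$ with respect to $D\mu$. By \eqref{eq:piece} we get $1/4\leq2\tr(\Pi\Delta_k)+8\eta M$, and so $\tr(\Pi\Delta_k)\geq1/16$. Summing over $k$ gives $\tr(\Pi\Delta)\geq\ell/16>4M^2$. This contradiction proves Proposition~\ref{prop:main}.\qed

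\section*{The data structure: proof of Theorem~\ref{thm:search}}
In this section $d$ is fixed, and the implied constants may depend on it. The structure resembles a partition tree, except that the children of a node may overlap.

\paragraph{One node.}
Let $\veps>0$ be a small constant that depends only on $d$. Let $Q$ be a set of $n$ points, where $n$ is large in terms of $\veps$. Let $N\subset Q$ be a set of at most $\veps^{-2}$ points that meets every open halfspace containing more than $\veps n$ points of $Q$. Such an $\veps$-net can be found deterministically in linear time \cite{chazelle_matousek}.

\begin{lemma}\label{lem:node}
There are boundedly many sets $Q_i\subset Q$ with $\sum_i\abs{Q_i}^{1+\beta}\leq n^{1+\beta}/2$ and with the following property. For every open halfspace $H$ that misses $N$, there is a set of indices $J$ such that
\[
  H\cap Q\subset\bigcup_{i\in J}Q_i\qquad\text{and}\qquad\sum_{i\in J}\abs{Q_i}^\beta\leq n^\beta/2 .
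\]
The sets $Q_i$ can be computed in time $O(n)$, and $J$ can be found from $H$ in time $O(1)$.
\end{lemma}
\begin{proof}
The affine functions that are non-negative on $N$ form a polyhedral cone. It is generated by a set $Y$ of $\veps^{-O(1)}$ functions. Each set $\{y<0\}$ with $y\in Y$ contains at most $\veps n$ points of $Q$. By Carath\'eodory's theorem, an open halfspace that misses $N$ is covered by at most $D$ of these sets. So it suffices to find cheap covers for the sets $\{y<0\}\cap Q$.

Divide $Q$ into $\veps^{-O(1)}$ classes according to which functions of $Y$ are negative. Let $X$ contain one point from each class, and let $\mu$ give this point the fraction of $Q$ that lies in its class. Let $Y'\subset Y$ be non-empty, and let $\nu$ be uniform on $Y'$. The halfspace graph $E\subset X\times Y'$ has $(\mu\times\nu)(E)\leq\veps$. So, by Lemma~\ref{lem:reduction}, for every probability measure $\omega$ on $E$ there is a non-empty rectangle $S\times T\subset X\times Y'$ with
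\[
  \omega(S\times T)\geq K_0\bigl(\mu(S)\nu(T)\bigr)^\beta,\qquad K_0=(c_d^2/\veps)^{1/(6\kappa)} .
\]
Apply this repeatedly, with $\omega$ uniform on the edges that are not yet covered. As in the usual analysis of greedy covering, we cover $E$ by rectangles $S_j\times T_j$ with
\[
  \sum_j\bigl(\mu(S_j)\nu(T_j)\bigr)^\beta\leq\frac{1+\log(\abs X\abs{Y})}{K_0}\leq\gamma,\qquad\text{where }\gamma=\veps^{1/(7\kappa)}.
\]
The last inequality holds because $\veps$ is small.

Consider one of the rectangles. Put $s=\mu(S_j)$, $t=\nu(T_j)$ and $v=\min(s,t)$. We may assume that $n\geq\abs Y$, so that $tn\geq1$. Split the $sn$ points in the classes of $S_j$ into at most $2s/v$ pieces $Q_i$ of size at most $2vn$, and attach these pieces to every $y\in T_j$. The pieces of this rectangle satisfy
\begin{align*}
  \sum_i(\abs{Q_i}/n)^{1+\beta}&\leq s(2v)^\beta\leq2(st)^\beta,\\
  t\sum_i(\abs{Q_i}/n)^\beta&\leq4\max(s,t)\,v^\beta\leq4(st)^\beta .
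\end{align*}
Define the \emph{cost} of $y$ as the sum of $(\abs{Q_i}/n)^\beta$ over all pieces attached to it. These pieces cover $\{y<0\}\cap Q$. The average cost over $Y'$ is at most $4\gamma$, so at least half of the elements of $Y'$ have cost at most $8\gamma$.

Start with $Y'=Y$. Record the covers of the cheaper half of $Y'$, remove that half, and repeat. This ends after $O(\log(1/\veps))$ rounds. The sum of $(\abs{Q_i}/n)^{1+\beta}$ over all the pieces is then $O(\gamma\log(1/\veps))$, and every open halfspace that misses $N$ has a cover of cost at most $8D\gamma$. Both quantities are below $1/4$ if $\veps$ is small enough.

Forming the classes and the pieces takes linear time. Everything else is an exhaustive search of bounded size, in which it suffices to compute the costs to constant precision.
\end{proof}

\paragraph{The recursion.}
A node stores $N$ and recursively built structures for the sets $Q_i$. Sets of bounded size are stored as lists. Given $H$, we check whether it meets $N$. If it does not, we query the children with indices in $J$. The preprocessing time and the query time satisfy
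\[
  t_{\mathrm{pre}}(Q)\leq O(n)+\sum_it_{\mathrm{pre}}(Q_i),\qquad t_{\mathrm{query}}(Q)\leq O(1)+\max_J\sum_{i\in J}t_{\mathrm{query}}(Q_i).
\]
By Lemma~\ref{lem:node} and induction, they are $O(n^{1+\beta})$ and $O(n^\beta)$. This proves Theorem~\ref{thm:search}.\qed

\paragraph{Proof of Corollary~\ref{cor:algorithms}.}
The reductions are standard. The map $q\mapsto(q,\abs q^2)$ turns open balls, and complements of closed balls, into open halfspaces of $\R^{d+1}$. Put the points in a random order, build a balanced binary tree on this order, and store the structure of Theorem~\ref{thm:search} at every node of the tree.

Given a query point and a radius $r$, a descent of the tree finds the first point at distance less than $r$ in time $O(n^{1-1/\kappa_{d+1}})$. Repeating this, we visit the successive minima of the distance along the order. Their expected number is $O(\log n)$, and the last of them is a nearest neighbor. Furthest neighbors are found in the same way.

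A bichromatic closest pair and the diameter each take $n$ such queries. By \cite{aesw}, the minimum spanning tree reduces to bichromatic closest pairs at the cost of a polylogarithmic factor. Since $8/9<0.9$, the logarithmic factors are absorbed when $d$ is large.\qed

\section*{Remarks and open problems}
\begin{enumerate}
\item The exponent in Theorem~\ref{thm:density} cannot be less than $\sqrt{d/2}-O(1)$. This follows from a known lifting argument; compare \cite{erickson,afshani}. Let $A$ be a maximal $\veps$-separated subset of the unit sphere of $\R^k$. Form a bipartite graph on two copies of $A$, joining $x$ to $u$ when $\abs{\ip{x,u}}\leq3\veps$. Its density is $\Omega_k(\veps)$.

Suppose that $S\times T$ is complete, and replace each point of $S$ and $T$ by a cap of radius $\veps/2$. The symmetric convex hulls of the two resulting sets satisfy $\abs{\ip{x,u}}\leq4\veps$. So the Blaschke--Santal\'o inequality gives $\abs S\abs T=O_k(\veps^k)\abs A^2$, and the exponent is at least $k/2$. The condition $\ip{x,u}^2\leq9\veps^2$ is linear in $xx^{\mathsf T}$, so this is a halfspace graph in dimension $\binom{k+1}2$.

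\item Before the lifting, the same graph is the incidence graph of points and slabs in $\R^k$. So the exponent is already linear in the dimension for intersections of two halfspaces, and therefore for simplices. In particular, our theorem does not improve the constant in Pach's theorem itself.

\item We have not determined the exponent, and we expect that it is $d^{1/2+o(1)}$. The value $8/9$ comes from balancing $M\approx D^2/\kappa^2$ against $\kappa\approx M^4\log D$. Of the four factors of $M$, two count the applications of Lemma~\ref{lem:step}, one is the cost of each application, and one is the accuracy needed in \eqref{eq:upper}. What is the smallest dimension in which the classical bounds fail to be tight?

\item Splitting the points into groups of size $n^\delta$, for $0<\delta\leq1$, turns Theorem~\ref{thm:search} into a structure with space $O(n^{1+\delta})$ and query time $O(n^{1-\delta/\kappa_d})$. For every fixed $\delta$, this beats the classical trade-off when $d$ is large. We do not know if the query time $n^{1-1/\lfloor d/2\rfloor}$ can be improved by a power of $n$ with linear space.

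\item Weak $\veps$-nets for convex sets exhibit a similar gap. Bhore, Browne and Zheng \cite{bbz} recently proved a lower bound with exponent $\sqrt{d/2}+O(1)$, whereas the upper bound of Rubin \cite{rubin} has exponent about $d-1/2$. Our argument does not apply there, because a thin convex set need not lie in a halfspace with few points. Is that exponent also $o(d)$?
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{afshani} P.~Afshani. Improved pointer machine and I/O lower bounds for simplex range reporting and related problems. \emph{Internat. J. Comput. Geom. Appl.} 23, 2013.
\bibitem{aesw} P.~K.~Agarwal, H.~Edelsbrunner, O.~Schwarzkopf, and E.~Welzl. Euclidean minimum spanning trees and bichromatic closest pairs. \emph{Discrete Comput. Geom.} 6, 1991.
\bibitem{agarwal_erickson} P.~K.~Agarwal and J.~Erickson. Geometric range searching and its relatives. In \emph{Advances in Discrete and Computational Geometry}, Contemp. Math. 223, 1999.
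\bibitem{ahlswede_gacs} R.~Ahlswede and P.~G\'acs. Spreading of sets in product spaces and hypercontraction of the Markov operator. \emph{Ann. Probab.} 4, 1976.
\bibitem{apfelbaum_sharir} R.~Apfelbaum and M.~Sharir. Large complete bipartite subgraphs in incidence graphs of points and hyperplanes. \emph{SIAM J. Discrete Math.} 21, 2007.
\bibitem{bmnt} I.~B\'ar\'any, R.~Meshulam, E.~Nevo, and M.~Tancer. Pach's selection theorem does not admit a topological extension. arXiv:1610.05053.
\bibitem{barthe} F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.} 134, 1998.
\bibitem{bbz} S.~Bhore, R.~Browne, and D.~W.~Zheng. Strong lower bounds for weak epsilon-nets. arXiv:2610.40982.
\bibitem{bkms} M.~Braverman, G.~Kol, S.~Moran, and R.~R.~Saxena. Near optimal distributed learning of halfspaces for two parties. In \emph{Proc. COLT}, 2021.
\bibitem{bukh_hubard} B.~Bukh and A.~Hubard. On a topological version of Pach's overlap theorem. arXiv:1708.04350.
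\bibitem{chan} T.~M.~Chan. Optimal partition trees. \emph{Discrete Comput. Geom.} 47, 2012.
\bibitem{chan_harpeled} T.~M.~Chan and S.~Har-Peled. On the number of incidences when avoiding an induced biclique in geometric settings. In \emph{Proc. SODA}, 2023.
\bibitem{chazelle_matousek} B.~Chazelle and J.~Matou\v{s}ek. On linear-time deterministic algorithms for optimization problems in fixed dimension. \emph{J. Algorithms} 21, 1996.
\bibitem{clarkson} K.~L.~Clarkson. New applications of random sampling in computational geometry. \emph{Discrete Comput. Geom.} 2, 1987.
\bibitem{erickson} J.~Erickson. New lower bounds for halfspace emptiness. In \emph{Proc. FOCS}, 1996.
\bibitem{forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.
\bibitem{fglnp} J.~Fox, M.~Gromov, V.~Lafforgue, A.~Naor, and J.~Pach. Overlap properties of geometric expanders. \emph{J. Reine Angew. Math.} 671, 2012.
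\bibitem{fps} J.~Fox, J.~Pach, and A.~Suk. A polynomial regularity lemma for semialgebraic hypergraphs and its applications in geometry and property testing. \emph{SIAM J. Comput.} 45, 2016.
\bibitem{gromov} M.~Gromov. Singularities, expanders and topology of maps. Part 2. \emph{Geom. Funct. Anal.} 20, 2010.
\bibitem{haussler_welzl} D.~Haussler and E.~Welzl. $\veps$-nets and simplex range queries. \emph{Discrete Comput. Geom.} 2, 1987.
\bibitem{matousek} J.~Matou\v{s}ek. Reporting points in halfspaces. \emph{Comput. Geom.} 2, 1992.
\bibitem{pach} J.~Pach. A Tverberg-type result on multicolored simplices. \emph{Comput. Geom.} 10, 1998.
\bibitem{rothvoss} T.~Rothvoss. A direct proof for Lovett's bound on the communication complexity of low rank matrices. arXiv:1409.6366.
\bibitem{rubin} N.~Rubin. Stronger bounds for weak epsilon-nets in higher dimensions. arXiv:2104.12654.
\bibitem{williams} R.~Williams. On the difference between closest, furthest, and orthogonal pairs: nearly-linear vs barely-subquadratic complexity. In \emph{Proc. SODA}, 2018.
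\end{thebibliography}

\end{document}
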